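\documentclass[final]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\phi}{\varphi}

\title[Rigidity of invisibility at one or two frequencies]{The rigidity of electromagnetic invisibility at one or two frequencies, and the impossibility of nonmagnetic cloaks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} {\it The perfect cloaks of transformation optics are magnetic, and singular at the boundary of the cloaked region. We ask whether a device that has to work at only one or two frequencies can avoid these features. We allow arbitrary smooth positive definite permittivity $\eps$ and permeability $\mu$ in the cloaking layer. They need not be proportional or close to the identity, and no bounds are imposed at the cloaking interface. We show that invisibility at two frequencies forces the layer to be the push-forward of the vacuum by a diffeomorphism. One frequency suffices if $\det\eps=\det\mu$ or if $\mu=I$. In particular, no smooth nonmagnetic medium other than the vacuum is invisible at any frequency, however anisotropic it is. We also show that the degeneracy of the standard cloak is optimal among perfect cloaks with bounded parameters.}
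\medskip

\section{Introduction}

An invisibility cloak is a layer of material around a region $D$ which returns every incident wave as if the layer and the region were empty. The standard construction, found in \cite{GLU} for electrostatics and in \cite{Le,PSS} for waves, blows a point up to $D$ and pushes the vacuum forward by this map. The resulting permittivity $\eps$ and permeability $\mu$ are equal, so the material must respond as strongly to magnetic fields as to electric ones. Moreover, one of their eigenvalues tends to zero at $\p D$.

Because of this degeneracy there are several notions of solution: the finite energy solutions of \cite{GKLU}, the self-adjoint realizations of \cite{We}, and limits of solutions in approximate cloaks. Lassas and Zhou \cite{LZ} showed that, when $D$ contains a source, these limits have a Dirac distribution on $\p D$ and belong to neither of the first two classes; see also \cite{NT}. All these works start from the transformation medium. One would like to know whether the difficulties belong to this design or to perfect invisibility itself. Other designs have been proposed, among them nonmagnetic cloaks \cite{CCKS} and cloaks built on a curved virtual space \cite{LT}. Can such a device be exact, at least at the frequency for which it is made?

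This is a uniqueness question for the anisotropic inverse problem for Maxwell's equations, in which one of the two media is the vacuum. For isotropic media, uniqueness at a fixed frequency was proved in \cite{CP,OPS}. For anisotropic media with $\mu$ a scalar multiple of $\eps$, it was proved from time domain data in \cite{KLS}, and at a fixed frequency within a known admissible conformal class in \cite{KSaU}. If $\eps$ and $\mu$ are not proportional, the system has two different complex characteristic cones, and these methods do not apply.

More is known for scalar equations. Degenerate conductivities in the plane are studied in \cite{ALP}. In higher dimensions, rigidity of the Euclidean metric among nearby metrics was recently proved by Lin \cite{Lin} and by Mu\~noz-Thon and Stefanov \cite{MS1}, and at a fixed energy in \cite{MS2}. The preprint \cite{OAI} gives global uniqueness for the smooth anisotropic Calder\'on problem at zero frequency.

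Here we treat the full Maxwell system, with no smallness assumption. We prove the following for media that are smooth outside $D$.

\begin{enumerate}
\item A medium that is invisible at two frequencies is a push-forward of the vacuum. No relation between $\eps$ and $\mu$ is assumed.

\item The same holds at one frequency under the single scalar condition $\det\eps=\det\mu$. This covers every Riemannian virtual space.

\item A nonmagnetic medium that is invisible at one frequency is the vacuum.

\item These statements do not depend on the model adopted at $\p D$. We use only that sources in the layer produce fields, and that reciprocity holds.

\item If such a cloak has bounded parameters and the tangential electric field vanishes on $\p D$, then it is the blow-up of a point and $\eps^{-1}\notin L^{1/2}$. The standard cloak has $\eps^{-1}\in L^p$ for all $p<1/2$, so this is sharp.
\end{enumerate}

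The proof continues the vacuum across the boundary of the region where it is already known. It studies the operator that transfers vacuum solutions to solutions in the medium, and alternately improves the locality of this operator and the size of the coefficient difference. A scheme of this kind, for scalar equations, is the basis of \cite{OAI}. Combining a quadratic error with interpolation is the mechanism of \cite{Lin}. We do not use the theorems of those papers. Our localization comes from explicit multipoles that saturate a limiting Carleman weight, in the sense of \cite{KSjU,DKSU}, along a sphere. It needs only a one-variable Carleman estimate, and therefore tolerates two characteristic cones.

We do not prove uniqueness for two arbitrary anisotropic media, and we do not treat jumps inside the layer. Nor do we classify all media that are invisible at a single frequency; see Remark \ref{rmk:one}.

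Section \ref{sec:setting} defines invisibility and states the main result, Theorem \ref{thm:main}. Section \ref{sec:motif} studies weak perturbations of the vacuum and explains where the hypotheses come from. The proofs are in Section \ref{sec:proof}. The Appendix contains the Carleman estimate and the facts about spherical waves that we use.

\section{Transformation media and perfect invisibility}\label{sec:setting}

Let $U\subset\R^3$ be a connected open set whose complement $D$ is compact, possibly empty. A {\em medium} in $U$ is a pair $(\eps,\mu)$ of $C^\infty$ real symmetric positive definite matrix functions on $U$ which equal $I$ outside a compact subset of some open ball $B_0\supset D$. For a frequency $\omega>0$ and $u=(E,H)$ put
\[
Lu=(\nabla\times H+i\omega\eps E,\ \nabla\times E-i\omega\mu H).
\]
This operator is formally symmetric for the bilinear pairing $\langle u,u'\rangle=\int u\cdot u'\,dx$. We write $L_0$ for the vacuum operator and $S_0$ for its outgoing inverse in $\R^3$.

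Under changes of variables, fields transform as 1-forms and sources as 2-forms. For an orientation-preserving local diffeomorphism $\Phi$, let
\[
\Phi^*I=\det(D\Phi)\,(D\Phi^TD\Phi)^{-1}.
\]
If $\eps=\mu=\Phi^*I$, then $L\Phi^*=\Phi^*L_0$. For invertible $\Phi$, this medium is the push-forward of the vacuum by $F=\Phi^{-1}$.

\subsection{Invisibility without interface conditions}

A {\em solution operator} at frequency $\omega$ is a continuous linear map $S:C_c^\infty(U)^6\to C^\infty(U)^6$ such that $SJ$ satisfies the Silver--M\"uller radiation condition and
\begin{equation}\label{eq:S}
LSJ=J,\qquad \langle SJ,J'\rangle=\langle J,SJ'\rangle .
\end{equation}
Whatever happens in $D$ and on $\p D$ enters only through $S$. Note that \eqref{eq:S} implies $SLu=u$ for $u\in C_c^\infty(U)^6$.

Let $u_0$ solve $L_0u_0=0$ in $\R^3$, and let $\chi\in C_c^\infty(\R^3)$ equal $1$ on $B_0$. The total field produced by the incident wave $u_0$ is
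\[
Tu_0=(1-\chi)u_0+SL_0(\chi u_0).
\]
It solves $LTu_0=0$ in $U$ and does not depend on $\chi$. We call the medium {\em invisible at $\omega$} if it has a solution operator for which $Tu_0=u_0$ outside $B_0$ for all $u_0$. By density, it is equivalent to ask this for plane waves.

If $\Sigma$ is compact and $\Phi:U\to\R^3\setminus\Sigma$ is a diffeomorphism equal to the identity near infinity, then $\eps=\mu=\Phi^*I$ is invisible at all frequencies, with $S=\Phi^*S_0\Phi_*$. The standard cloak corresponds to $F(y)=(1+|y|/2)y/|y|$, smoothly joined to the identity near $|y|=2$. Our main theorem is the converse.

\begin{theorem}\label{thm:main}
Let $(\eps,\mu)$ be a medium in $U$ satisfying one of the following conditions.
\begin{enumerate}[\rm(i)]
\item It is invisible at two different frequencies.
\item It is invisible at one frequency, and $\det\eps=\det\mu$.
\item It is invisible at one frequency, and $\mu=I$.
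\end{enumerate}
Then there are a compact set $\Sigma$ and a diffeomorphism $\Phi:U\to\R^3\setminus\Sigma$, equal to the identity outside $B_0$, such that
\[
\eps=\mu=\Phi^*I,\qquad Tu_0=\Phi^*u_0\qquad\text{in }U.
\]
In particular, $\eps=I$ in case {\rm(iii)}.
\end{theorem}

For regular media this is a statement about the inverse boundary value problem. The Cauchy data set of a medium in $\Omega$ consists of the pairs $(\nu\times E,\nu\times H)|_{\p\Omega}$ of all $H(\mathrm{curl})$ solutions of $Lu=0$.

\begin{corollary}\label{cor:regular}
Let $\Omega$ be a smooth bounded domain with connected complement. Let $(\eps,\mu)$ be a medium in $\R^3$ with $\eps-I$ and $\mu-I$ supported in $\Omega$. If its Cauchy data set equals that of the vacuum at two frequencies, then $\eps=\mu=\Phi^*I$ for a diffeomorphism $\Phi$ of $\R^3$ that is the identity outside $\Omega$. One frequency suffices if $\det\eps=\det\mu$. If $\mu=I$, one frequency gives $\eps=I$.
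\end{corollary}

The second corollary measures the singularity that a cloak must have. Its boundary condition is the one satisfied on the outer side of the interface in \cite{We,LZ}.

\begin{corollary}\label{cor:singular}
In Theorem \ref{thm:main}, let $D$ be the closure of a nonempty connected Lipschitz domain. Suppose that $\eps$ is bounded and that the total fields of all plane waves satisfy $\nu\times E=0$ on $\p D$. Then $\Sigma$ is a single point, and
\[
\int_{U\cap B_0}|\eps^{-1}|^{1/2}\,dx=\infty .
\]
\end{corollary}

The exponent cannot be lowered, since $|\eps^{-1}|$ is comparable to $(|x|-1)^{-2}$ in the standard cloak.

\section{Motivation: scattering by a weak perturbation of the vacuum}\label{sec:motif}

Let $\cQ=\{\zeta\in\C^3:\zeta\cdot\zeta=-\omega^2\}$, and let $L_0(\zeta)$ be the matrix obtained from $L_0$ by replacing $\nabla$ with $\zeta$. It is invertible for $\zeta\notin\cQ$. For $\zeta\in\cQ$, its kernel consists of the pairs $(E,\zeta\times E/(i\omega))$ with $\zeta\cdot E=0$.

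If $(\Delta+\omega^2)f=0$, then
\[
\big(\nabla\times(fe_j),\ (i\omega)^{-1}\nabla\times\nabla\times(fe_j)\big),\qquad j=1,2,3,
\]
are vacuum solutions. We collect them as the columns of a matrix $\cP f$ and write $\cP e^{\zeta\cdot y}=\pi(\zeta)e^{\zeta\cdot y}$. The columns of $\pi(\zeta)$ span $\ker L_0(\zeta)$.

Put $\alpha=\eps-I$, $\beta=\mu-I$ and $h=\mathrm{diag}(\alpha,-\beta)$. Then $e^{\zeta\cdot y}(\pi(\zeta)+\sigma(y,\zeta))$ is annihilated by $L$ exactly when
\begin{equation}\label{eq:sigma}
L_0(\nabla+\zeta)\sigma+i\omega h\pi=-i\omega h\sigma .
\end{equation}
For a weak perturbation we drop the right side. To remove the freedom of changing variables, we impose
\begin{equation}\label{eq:gauge}
\beta_{13}=\beta_{23}=\beta_{11}+\beta_{22}=0 .
\end{equation}
We write $\ell(\alpha,\beta)=0$ for the linear conditions \eqref{eq:gauge}, supplemented by $\mathrm{tr}(\alpha-\beta)=0$ in case (ii) and by $\beta=0$ in case (iii).

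The next lemma treats perturbations proportional to $e^{\xi\cdot y}$. Let
\[
q(\xi)=\xi_3\,(\xi\cdot\xi)\prod_\omega(\xi\cdot\xi+4\omega^2)(\xi\cdot\xi+12\omega^2),
\]
where the product is over the one or two frequencies of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:born}
Let $\xi\in\C^3$ with $q(\xi)\ne0$, and let $\alpha,\beta$ be constant complex symmetric matrices with $\ell(\alpha,\beta)=0$. Suppose that for each of the frequencies there is a polynomial matrix $\sigma(\zeta)$ with
\[
L_0(\xi+\zeta)\sigma(\zeta)+i\omega h\pi(\zeta)=0\qquad\text{on }\cQ .
\]
Then $\alpha=\beta=0$, and $\sigma=0$ on $\cQ$.
\end{lemma}

\begin{proof}
Suppose that $\zeta$ and $\zeta'=-\xi-\zeta$ both lie in $\cQ$. Since $L_0(\xi+\zeta)^T=L_0(\zeta')$, we have
\begin{equation}\label{eq:orth}
\alpha(E,E')=\beta(H,H')
\end{equation}
for $(E,H)\in\ker L_0(\zeta)$ and $(E',H')\in\ker L_0(\zeta')$.

Write $\xi=-2sn$ with $n\cdot n=1$, and let $t^2=-\omega^2-s^2$. Both $s$ and $t$ are nonzero. Let $(e,e^\perp,n)$ be any positively oriented complex orthonormal frame, and take $\zeta=sn+te$, $\zeta'=sn-te$. With $m=-se+tn$, the kernel of $L_0(\zeta)$ contains $(e^\perp,m/(i\omega))$ and $(m/(i\omega),-e^\perp)$. The same holds for $\zeta'$ with $-t$ in place of $t$. So \eqref{eq:orth} gives
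\begin{align*}
\omega^2\alpha(e^\perp,e^\perp)+s^2\beta(e,e)-t^2\beta(n,n)&=0,\\
\omega^2\beta(e^\perp,e^\perp)+s^2\alpha(e,e)-t^2\alpha(n,n)&=0,\\
sA(e,e^\perp)+tB(n,e^\perp)&=0,
\end{align*}
where $A=\alpha+\beta$ and $B=\alpha-\beta$. Changing the sign of $t$ shows that both terms in the last line vanish.

It follows that the form $A$ is a scalar $A_\perp$ on $n^\perp$. The sum of the first two lines then gives $A(n,n)=-A_\perp$. Hence, for some $X\in\C^3$,
\begin{equation}\label{eq:A}
A=\xi X^T+X\xi^T-(\xi\cdot X)I .
\end{equation}
Their difference is $\omega^2B(e^\perp,e^\perp)-s^2B(e,e)+t^2B(n,n)=0$. Comparing this with the same identity for the frame $(e^\perp,-e,n)$, we find that $B$ is a scalar $B_\perp$ on $n^\perp$. Thus $B=\mathrm{diag}(B_\perp,B_\perp,B_n)$ in the frame, and
\begin{equation}\label{eq:B}
(\omega^2-s^2)B_\perp=(\omega^2+s^2)B_n .
\end{equation}

In case (i), \eqref{eq:B} holds for two values of $\omega^2$. In case (ii), $B_n=-2B_\perp$, so $(3\omega^2+s^2)B_\perp=0$. In case (iii), $A=B$, so $B_n=-B_\perp$ and $2\omega^2B_\perp=0$. In every case $B=0$, and so $2\beta=A$.

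Now \eqref{eq:gauge} and \eqref{eq:A} give $\xi_3X_3=0$, and then $\xi_3X_1=\xi_3X_2=0$. Hence $\alpha=\beta=0$. Finally, $L_0(\xi+\zeta)$ is invertible on a dense subset of $\cQ$, so $\sigma=0$.
\end{proof}

\begin{remark}\label{rmk:one}
At one frequency, \eqref{eq:B} has nonzero solutions, and these are not infinitesimal changes of variables. Each hypothesis of Theorem \ref{thm:main} serves to remove this one scalar degree of freedom.
\end{remark}

Lemma \ref{lem:born} assumes that $\sigma$ is a polynomial in $\zeta$, that is, that $T$ is a differential operator. The main task is to show that invisibility makes this true up to a quadratic error.

\section{Continuation of the vacuum across an interface}\label{sec:proof}

Throughout, $\omega$ is any one of the frequencies of Theorem \ref{thm:main}.

\subsection{Reduction to a local problem}

Let $g=(\det\mu)\mu^{-1}$, which transforms as a Riemannian metric. Consider the open set of points near which $\eps=\mu=\Phi^*I$ for some $\Phi$. Such a $\Phi$ is a local isometry from $g$ to the Euclidean metric, so it is unique up to a rigid motion. Let $V$ be the component of this set that contains the exterior of $B_0$.

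\begin{lemma}\label{lem:develop}
There is an injective local diffeomorphism $\Phi:V\to\R^3$, equal to the identity outside $B_0$, such that in $V$
\[
\eps=\mu=\Phi^*I,\qquad Tu_0=\Phi^*u_0,\qquad SJ=\Phi^*S_0\Phi_*J\quad\text{for }J\in C_c^\infty(V)^6 .
\]
\end{lemma}

\begin{proof}
Continue the identity map as a local isometry along paths in $V$. Vacuum solutions are analytic, so the relation $Tu_0=\Phi^*u_0$ persists. Two branches at the same point therefore differ by a rigid motion that preserves every plane wave, and hence coincide. This defines $\Phi$.

Let $J$ be supported in an open subset of $V$ on which $\Phi$ is injective, and take $\chi=1$ on a sufficiently large ball. By reciprocity,
\[
\langle SJ,L_0(\chi u_0)\rangle=\langle J,Tu_0\rangle=\langle\Phi_*J,u_0\rangle=\langle S_0\Phi_*J,L_0(\chi u_0)\rangle .
\]
When $u_0$ ranges over plane waves, the first and last pairings give the far field patterns of $SJ$ and $S_0\Phi_*J$. By Rellich's lemma these fields agree near infinity; see \cite[Chapter 6]{CK}.

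Suppose $\Phi(x_1)=\Phi(x_2)=y$ with $x_1\neq x_2$. Let $u_y$ be the outgoing vacuum field of a dipole at $y$. Let $\chi_1$ be a cutoff with small support, equal to $1$ near $x_1$, and put
\[
J=-[L,\chi_1]\Phi^*u_y,\qquad u=SJ+\chi_1\Phi^*u_y .
\]
Then $u$ is a smooth solution in $U\setminus\{x_1\}$ and equals $u_y$ near infinity. Since $\Phi^{-1}(y)$ is discrete, $V\setminus\Phi^{-1}(y)$ is connected, and $u=\Phi^*u_y$ there. This is impossible, because $u$ is bounded near $x_2$. So $\Phi$ is injective, and the formula for $SJ$ follows by analytic continuation from infinity.
\end{proof}

Theorem \ref{thm:main} follows once we show that $V=U$. Suppose not. Expanding a $g$-geodesic ball centered in $V$ and close to $\p V\cap U$, we find a ball contained in $V$, of radius $r_*$ below the injectivity radius, with a point $p\in U\setminus V$ on its boundary. After a rigid motion of the virtual space, $\Phi$ maps this ball onto
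\[
B_*=B(r_*e_3,r_*),
\]
and $p$ corresponds to $0$.

Near $p$ we use the coordinates $y$ defined by the $g$-geodesics normal to the disc $\Phi^{-1}(B_*\cap\{y_3=r_*\})$. They agree with $\Phi$ on the ball, so by continuity they are nondegenerate at $p$. By the Gauss lemma, $g_{3j}=\delta_{3j}$. This means
\[
\mu_{13}=\mu_{23}=0,\qquad \mu_{11}\mu_{22}-\mu_{12}^2=1 .
\]
In case (iii) the coordinates are Cartesian, and in case (ii) the condition $\det\eps=\det\mu$ is invariant. So in every case $\ell(\alpha,\beta)$ equals a polynomial in $(\alpha,\beta)$ with no constant or linear terms.

Fix a small ball $O$ centered at $0$. For entire solutions $f$ of $(\Delta+\omega^2)f=0$, put $\cT f=T\cP f$. By Lemma \ref{lem:develop} and the continuity of $S$,
\begin{align}
&h=0\ \text{ and }\ \cT f=\cP f\quad\text{in }O\cap B_*, &&\sup_O|\cT e^{\zeta\cdot y}|\le Ce^{C|\zeta|},\label{eq:P1}\\
&SJ=S_0J\quad\text{in }O\cap B_*, &&\sup_O|SJ|\le C\|J\|_{C^{N_0}},\label{eq:P2}
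\end{align}
for $\zeta\in\cQ$, $J\in C_c^\infty(O\cap B_*)^6$ and some $N_0$. We will prove that $h=0$ near $0$. This gives $p\in V$, a contradiction.

Solutions of $Lu=0$ satisfy $\p_j(\eps^{jk}E_k)=0$, and
\[
\eps^{jk}\p_j\p_kE_i=\eps^{jk}\p_j(\p_kE_i-\p_iE_k)+\p_i(\eps^{jk}\p_jE_k)-(\p_i\eps^{jk})\p_jE_k .
\]
By Maxwell's equations, the right side is of first order in $u$. The same applies to $H$. Hence $\cL u=0$, where
\begin{equation}\label{eq:second}
\cL=\mathrm{diag}\big(\eps^{jk}\p_j\p_k\,I_3,\ \mu^{jk}\p_j\p_k\,I_3\big)+\text{smooth lower order terms}.
\end{equation}
We will often use the interior estimate
\begin{equation}\label{eq:interior}
|z(y)|+r|\nabla z(y)|\le Cr^{-3/2}\|z\|_{L^2(B(y,r))}+Cr^2\sup_{B(y,r)}|\cL z| ,
\end{equation}
and the corresponding estimates for all derivatives of Helmholtz solutions. The positive constants $C,c$ may depend on the medium, the frequencies and $p$, but not on the small and large parameters introduced below.

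\subsection{The range of the transfer operator}

We say that $\cT$ has {\em range $(w,P)$ at $x$} if
\[
|\cT f(x)|\le P\sup_{B(x,w)}|f|
\]
for all entire Helmholtz solutions $f$. The symbol of $\cT$ is
\[
s(x,\zeta)=e^{-\zeta\cdot x}(\cT e^{\zeta\cdot y})(x)=\pi(\zeta)+\sigma(x,\zeta).
\]
It is smooth in $x$ and holomorphic on $\cQ$. The remainder $\sigma$ solves \eqref{eq:sigma} and vanishes in $B_*$. Range $(w,P)$ implies $|s|\le Pe^{w|\zeta|}$. Conversely, this bound implies range $(Cw,CP)$ by Lemma \ref{lem:symbol}.

For small $R>0$ put $o=Re_3$, $t_*=10^{-4}$ and
\[
t(y)=\log\frac{|y-o|}{R},\qquad B^t=B(o,Re^t),\qquad \Lambda_t=B^t\setminus B_* .
\]
Then $B^0\subset B_*$. On the lens $\Lambda_t$ we have $|y|^2(1-R/r_*)\le R^2(e^{2t}-1)$, so $\Lambda_{t_*}\subset B(0,R/50)$.

\begin{proposition}\label{prop:range}
There are $\delta_0>0$ and $M\in\mathbb N$ such that, for all sufficiently small $R$, the operator $\cT$ has range $(\kappa^{1/2},\kappa^{-M})$ at $x$ in each of the following situations.
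\begin{enumerate}[\rm(a)]
\item We have $x\in\Lambda_{t-\delta}$, where $t\le t_*$ and $0<\delta\le\delta_0$. The operator $\cT$ has range $(\delta^3R,P)$ at every point of $\Lambda_t$, and
\[
\|h\|_{C^1(B^t)}\le\kappa,\qquad 0<\kappa\le\min(R,\delta^4),\qquad \log P\le\kappa^{-1/4}.
\]
\item We have $x\in B(0,R^4)\setminus B_*$ and $\kappa=R^{64}$.
\end{enumerate}
\end{proposition}

Part (b) starts the iteration of Section \ref{sec:iteration}, and part (a) continues it. The proof occupies the rest of this subsection and the next two.

We first obtain a crude range in situation (b). Let $|x'|<R^4$, and apply Lemma \ref{lem:three} to $\cT e^{\zeta\cdot(y-x')}$, with inner ball $B(R^2e_3,R^2)\subset B_*$ and $\theta=R^2$. By \eqref{eq:P1},
\[
|s(x',\zeta)|\le R^{-C}e^{CR^2|\zeta|}.
\]
So $\cT$ has range $(CR^2,R^{-C})$ on $B(0,R^4)$. Put $\delta=\delta_0$ and $P=R^{-C}$ in this situation.

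In both situations we now have range $(w,P)$ at $x$, with $w=\delta^3R$, $\kappa\le\min(R,\delta^4)$ and $\log P\le\kappa^{-1/4}$. We will use integers $k\ge C/\kappa$. Powers of $1/R$ and $1/\delta$ are then bounded by powers of $k$. Since $k\delta^2\ge\kappa^{-1/2}$, we also have
\begin{equation}\label{eq:kill}
P\,(1-c\delta^2+C\delta^3)^k\le1
\end{equation}
for the constants that occur below, provided that $\delta_0$ and then $R$ are small.

A Helmholtz solution in a ball is the locally uniform limit of the partial sums of its spherical wave expansion, and these are entire. Hence $f\mapsto\cT f(x)$ extends to a linear map $K$ on solutions in $B(x,2w)$, with
\begin{equation}\label{eq:K}
|Kf|\le P\sup_{B(x,w)}|f| .
\end{equation}
Let $O'=B^t\cap B(0,R/10)$ in situation (a), and $O'=B(0,R^4)$ in situation (b). For a Helmholtz solution $f$ in $B(0,R/5)$, the same approximation defines a solution $\cT f$ of $Lu=0$ in $O'$. It equals $\cP f$ in $O'\cap B_*$, and $\cT f(x)=Kf$.

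\subsection{Multipoles concentrated on a sphere}

Let $\nu_1,\nu_2,\nu_3$ be any real orthonormal frame with
\begin{equation}\label{eq:frame}
\Big|\nu_3-\frac{o-x}{|o-x|}\Big|\le c_0\delta,
\end{equation}
where $c_0$ is a small absolute constant. Put
\[
n=\tfrac12(\nu_1+\sqrt3\,\nu_3),\qquad \eta=n-i\nu_2,\qquad \varrho=|o-x|/\sqrt3,\qquad b_*=x+\varrho(n+\nu_1).
\]
With $\Gamma(y)=e^{i\omega|y|}/|y|$, define
\[
F_b(y)=\frac{(\eta\cdot\nabla)^k\Gamma(y-b)}{(2k-1)!!},\qquad m_b(y)=\frac{|\eta\cdot(y-b)|}{|y-b|^2}.
\]
By \eqref{eq:bessel},
\begin{equation}\label{eq:F}
|F_b(y)|\le C|y-b|^{-1}m_b(y)^k\qquad\text{for }|y-b|\le1 .
\end{equation}

\begin{lemma}\label{lem:multipole}
If $|b-b_*|\le c_0\delta R$ and $k\ge C/\kappa$, then
\[
|KF_b|\le k^Ce^{C\kappa k}\,m_b(x)^k .
\]
\end{lemma}

\begin{proof}
The quantity $|\eta\cdot(y-b)|$ is the distance from $y$ to the line through $b$ with direction $n'=\frac12(\sqrt3\,\nu_1-\nu_3)$. Let $a$ be the point of this line with $(a-x)\cdot(b-x)=0$. When $b=b_*$ we have
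\[
b=x+|o-x|(\nu_3+n'),\qquad a=x+|o-x|(\nu_3-n').
\]
So, for small $c_0$, the sphere with diameter $[a,b]$ passes through $x$ and lies in $B^{t(x)+\delta/8}$. The points $a$ and $b$ lie in $B(0,2R)$, at distance at least $R/4$ from the complement of $B_*$.

Let $\vartheta(y)$ be the angle at $y$ of the triangle with vertices $a,b,y$. Put $m=m_b(x)$, which is comparable to $1/R$. Computing the area of the triangle in two ways gives
\begin{equation}\label{eq:saturate}
m_b(y)=m\,e^{\phi(y)}\sin\vartheta(y),\qquad \phi(y)=\log\frac{|y-a|}{|y-b|}-\log\frac{|x-a|}{|x-b|}.
\end{equation}
We have $|\nabla\phi|=|a-b|/(|y-a||y-b|)$. The trace of $\nabla^2\phi$ on the plane with unit normal $\xi$ is
\[
2\,\frac{((y-a)\cdot\xi)^2}{|y-a|^4}-2\,\frac{((y-b)\cdot\xi)^2}{|y-b|^4},
\]
and this vanishes when $\xi\cdot\nabla\phi=0$. Thus $-\phi$ satisfies \eqref{eq:pc}.

In each situation we choose a solution $u$ with $u(x)=KF_b$ and a cutoff $\chi$. We put $z=u-\cP F_b$ outside $B_*$ and $z=0$ in $B_*$, and we show that
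\begin{equation}\label{eq:edge}
|z|+|\nabla z|\le k^Cm^ke^{k\phi}\qquad\text{on }\operatorname{supp}\nabla\chi .
\end{equation}
In both situations $u=\cP F_b$ on the inner side of $\p B_*$, so $z$ is smooth. By \eqref{eq:F} and \eqref{eq:saturate},
\begin{equation}\label{eq:source}
|\cL z|\le k^Cm^ke^{k\phi}.
\end{equation}
In view of \eqref{eq:interior} with $r=R/k$, it is enough to bound $|z|$ within distance $R/k$ of $\operatorname{supp}\nabla\chi$.

\smallskip
{\em Situation} (a). Take $u=\cT F_b$. Let $\chi=1$ on $B^{t-\delta/2}$, with support in $B^{t-\delta/4}$. Points of $\Lambda_t\setminus B^{t-3\delta/4}$ have distance at least $c\delta R$ from the sphere with diameter $[a,b]$. So $\cos\vartheta\ge c\delta$ there, and $\sin\vartheta\le1-c\delta^2$. Also $|\nabla\log m_b|\le C/R$ on $B(0,R/10)$. The assumed range therefore gives
\[
|u|\le CR^{-1}P\,m^ke^{k\phi}(1-c\delta^2+C\delta^3)^k
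\]
at these points. Now \eqref{eq:kill} yields \eqref{eq:edge}.

\smallskip
{\em Situation} (b). Let $\chi_b$ be supported in $B(b,R/8)$ and equal to $1$ on $B(b,R/16)$. Take
\[
u=SJ,\qquad J=L_0\big((1-\chi_b)\cP F_b\big).
\]
Since $\cP F_b$ is outgoing, \eqref{eq:P2} gives $u=(1-\chi_b)\cP F_b$ in $O\cap B_*$, and $|u|\le k^C(Cm)^k$ in $O$. By unique continuation (Lemma \ref{lem:three}), $u=\cT F_b$ in $O'$. Hence $u(x)=KF_b$.

Let $A\ge20$, and let $R$ be small in terms of $A$. In the shell $AR/2<|y|<4AR$ we have $Lu=0$ and $m_b\le Cm/A$. So $|u|\le k^C(Cm/A)^k$ on the part of the shell that lies in $B_*$. Apply Lemma \ref{lem:three} along chains of balls with radii comparable to $AR$. This gives
\[
|u|\le k^C(CA^{-\theta}m)^k\qquad\text{for }3AR/4\le|y|\le3AR,
\]
with $C$ and $\theta>0$ independent of $A$. On this set $\phi\ge-1$. Fix $A$ so large that $CA^{-\theta}\le e^{-1}$. Then \eqref{eq:edge} holds if $\chi=1$ on $B(0,AR)$ and $\chi$ is supported in $B(0,2AR)$. Since $h$ vanishes to infinite order at $0$, we also have $\|h\|_{C^1(B(0,2AR))}\le\kappa$ for small $R$.

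\smallskip
In both situations, $\chi z$ is supported at distance at least $R/4$ from $a$ and $b$. Rescale by $R$ and apply Lemma \ref{lem:carleman} with the weight $-\phi$, with $\tau=k$, and with $C\kappa$ in place of $\kappa$. By \eqref{eq:edge} and \eqref{eq:source},
\[
\|e^{-k\phi}\chi z\|_{L^2}\le k^Ce^{C\kappa k}m^k .
\]
Since $\phi(x)=0$, the lemma follows from \eqref{eq:interior} on $B(x,R/k)$.
\end{proof}

\subsection{From multipoles to plane waves}

Consider first
\begin{equation}\label{eq:tangent}
\zeta=\lambda\nu_1+i\sqrt{\lambda^2+\omega^2}\,\nu_2,\qquad \lambda\ge C/(\kappa R),
\end{equation}
where the frame satisfies \eqref{eq:frame}. Then $\eta\cdot\zeta\ge3\lambda/2$. Take
\[
k=\lfloor3\lambda\varrho/2\rfloor,\qquad W=\{b:\ \nu_1\cdot(b-x)<3\varrho/2,\ |b-x|<10R\}.
\]
We claim that
\begin{equation}\label{eq:peak}
m_b(x)\le\frac1{2\varrho}\Big(1-c\,\frac{|b-b_*|^2}{R^2}\Big)\qquad\text{for }b\in\p W .
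\end{equation}
On the spherical part this follows from $m_b(x)\le1/(10R)$. On the flat part put $d=b-x$. Write the projection of $d$ onto the span of $n$ and $\nu_2$ as $|\eta\cdot d|\,e$, with $e$ a unit vector in that span. Then $\nu_1\cdot e=n\cdot e/2$, so $\nu_1\cdot(d-\varrho e)=\varrho(1+|n-e|^2/4)$. Therefore
\begin{align*}
|d|^2-2\varrho|\eta\cdot d|&=|d-\varrho e|^2-\varrho^2\\
&=|d-\varrho e-\varrho\nu_1|^2+\tfrac12\varrho^2|n-e|^2\ \ge\ \tfrac13|b-b_*|^2 ,
\end{align*}
which proves \eqref{eq:peak}.

The function $G(b)=KF_b$ solves the Helmholtz equation in $|b-x|>2w$. Within distance $R/k$ of $\p W$ it satisfies
\[
|G(b)|\le k^Ce^{C\kappa k}(2\varrho)^{-k}.
\]
For $|b-b_*|\le c_0\delta R$ this follows from Lemma \ref{lem:multipole} and \eqref{eq:peak}. For the other $b$ it follows from \eqref{eq:K}, \eqref{eq:F}, \eqref{eq:peak} and \eqref{eq:kill}. By interior estimates, a bound of the same form holds for $\nabla G$ on $\p W$.

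Write Green's representation of $f(y)=e^{\zeta\cdot(y-x)}$ in $W$. Applying $(\eta\cdot\nabla_y)^k$ and then $K$ gives
\[
(\eta\cdot\zeta)^k\,s(x,\zeta)=\frac{(2k-1)!!}{4\pi}\int_{\p W}(G\,\p_\nu f-f\,\p_\nu G)\,dS .
\]
On $\p W$ we have $|f|\le e^{3\lambda\varrho/2}\le e^{k+1}$. Also $(2k-1)!!\le2(2k/e)^k$. The exponential factors cancel, and we obtain
\begin{equation}\label{eq:stangent}
|s(x,\zeta)|\le k^Ce^{C\kappa k}\Big(\frac{2k}{3\lambda\varrho}\Big)^k\le\lambda^Ce^{C\kappa R\lambda}.
\end{equation}

Now let $\zeta^0\in\cQ$ be arbitrary. Use orthonormal coordinates whose third axis is parallel to $o-x$, and put
\[
\rho=C_1\max\big(|\zeta^0|/\delta,\ 1/(\kappa R)\big)
\]
with $C_1$ large. Consider the complex curve $\cQ\cap\{\zeta_3=\zeta_3^0\}$. At its points with $|\zeta|=\rho$, the vectors $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$ are orthogonal, their lengths are comparable to $\rho$, and their third components are at most $\delta\rho/C_1$. These points therefore have the form \eqref{eq:tangent}. By \eqref{eq:stangent} and the maximum principle on the curve,
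\[
|s(x,\zeta^0)|\le\rho^Ce^{C\kappa R\rho}\le\kappa^{-C}\exp\big(C\kappa^{3/4}|\zeta^0|\big).
\]
Since $\kappa\le R$ is small, Lemma \ref{lem:symbol} completes the proof of Proposition \ref{prop:range}. \qed

\subsection{The iteration}\label{sec:iteration}

Expand $\sigma(y,\cdot)$ in the monomials $\zeta_1^i\zeta_2^j\zeta_3^l$ with $l\in\{0,1\}$, as in Lemma \ref{lem:symbol}. Let $\sigma_n(y)$ denote the collection of coefficients of total degree $n$. These are smooth functions. Put $N=2M+8$ and
\[
v=(\alpha,\beta,\sigma_0,\dots,\sigma_N),
\]
including the coefficients for both frequencies in case (i). The function $v$ does not depend on $R$. It vanishes in $B_*$, and hence to infinite order at $0$.

Let $\sigma^N$ be the part of $\sigma$ of degree at most $N$. Let $\mathcal A(\nabla)v$ be the list consisting of $\ell(\alpha,\beta)$ and the coefficients of $L_0(\nabla+\zeta)\sigma^N+i\omega h\pi$. This defines a differential operator with constant coefficients.

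By Lemma \ref{lem:born}, $\mathcal A(\xi)$ is injective whenever $q(\xi)\ne0$. By the Nullstellensatz, some power $q^{n_0}$ lies in the ideal generated by its maximal minors. Cramer's rule then gives a polynomial matrix $\mathcal B$ with
\begin{equation}\label{eq:null}
q(\nabla)^{n_0}v=\mathcal B(\nabla)\mathcal A(\nabla)v .
\end{equation}
(This device is classical; compare \cite{Sm}.)

On $\cQ$, multiplication by $\zeta_j$ changes the degrees of the monomials by $\pm1$. So \eqref{eq:sigma} and our choice of coordinates show that
\begin{equation}\label{eq:quadratic}
\mathcal A(\nabla)v=p_2(v)+p_1(\sigma_N,\sigma_{N+1}),
\end{equation}
where $p_1$ is linear and $p_2$ is a polynomial with no constant or linear terms.

Let $n_1\ge1$ bound the order of $\mathcal B$, and put $n_2=20n_1$. For a fixed smooth function $z$ and $0\le t\le t_*$, interpolation gives
\begin{equation}\label{eq:interp}
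\|z\|_{C^{n_1}(B^t)}\le CR^{-n_1}\|z\|_{L^\infty(B^t)}+C\|z\|_{L^\infty(B^t)}^{19/20}.
\end{equation}

For $\tau\ge\log(1/R)$ and $t_*/2\le t_0\le t_*$, put
\[
X=\tau/R,\qquad \gamma(t)=X^{-n_2}e^{-\tau(t_0-t)} .
\]
Let $H(\tau,t_0)$ be the statement that
\begin{itemize}
\item $|v|\le\gamma(t)$ on $B^t$ for $0\le t\le t_0$, and
\item $\cT$ has range $(X^{-4},X^{n_2M})$ at every point of $\Lambda_{t_0}$, for each of the frequencies.
\end{itemize}

\begin{lemma}\label{lem:step}
There is $C_2$ such that, for small $R$, $H(\tau,t_0)$ implies $H(3\tau/2,t_0')$ with $t_0'=t_0-C_2\tau^{-1}\log X$, provided that $t_0'\ge t_*/2$.
\end{lemma}

\begin{proof}
Put $\delta=1/X$, $t_1=t_0-\delta$ and $\tau'=3\tau/2$. Fix $t\in[\delta,t_0]$, and write $\gamma=\gamma(t)$, so that $\gamma\le R^{n_2}$. By \eqref{eq:interp}, $\|v\|_{C^{n_1}(B^t)}\le\gamma^{9/10}$.

All hypotheses of Proposition \ref{prop:range}(a) hold with $\kappa=\gamma^{1/2}$. Therefore
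\begin{equation}\label{eq:newrange}
\cT\text{ has range }(\gamma^{1/4},\gamma^{-M/2})\text{ on }\Lambda_{t-\delta}.
\end{equation}
Since $\pi$ has degree $2$, Lemma \ref{lem:symbol} gives
\[
|\sigma_N|+|\sigma_{N+1}|\le C\gamma^{N/4-M/2}=C\gamma^2\qquad\text{on }B^{t-\delta}.
\]
By \eqref{eq:null}, \eqref{eq:quadratic} and \eqref{eq:interp}, we get $|q(\nabla)^{n_0}v|\le C\gamma^{9/5}$ on $B^{t-\delta}$. As $t$ was arbitrary, the function $z=q(\nabla)^{n_0}v$ satisfies
\begin{equation}\label{eq:profile}
|z(y)|\le X^Ce^{-\tau'(t_1-t(y))}\qquad\text{on }B^{t_1}.
\end{equation}

The operator $q(\nabla)^{n_0}$ is a product of factors $\p_3$ and $\Delta+\lambda$, with $\lambda$ constant. We remove them one at a time. Let $z$ be a fixed smooth function that vanishes in $B_*$.

Suppose that $\p_3z$ satisfies \eqref{eq:profile}. For $y\in\Lambda_{t_1}$, integrate from $y$ to $(y_1,y_2,R)\in B_*$. The function $t$ decreases along this segment, so $z$ satisfies \eqref{eq:profile}.

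Suppose that $(\Delta+\lambda)z$ satisfies \eqref{eq:profile}. Let $\chi=1$ on $B^{t_1-1/\tau'}$, with support in $B^{t_1}$. Since $z$ and $\nabla z$ are bounded, $(\Delta+\lambda)(\chi z)$ satisfies \eqref{eq:profile} with a larger $C$. The weight $-t(y)$ satisfies \eqref{eq:pc}. Lemma \ref{lem:carleman}, rescaled by $R$ and used with $\kappa=C/\tau'$, gives
\[
\|e^{\tau'(t_1-t(\cdot))}\chi z\|_{L^2}\le X^C .
\]
Interior estimates on balls of radius $R/\tau'$ give \eqref{eq:profile} for $z$ where $t(y)\le t_1-3/\tau'$. On the rest of $B^{t_1}$ it holds because $z$ is bounded.

After a fixed number of steps we obtain \eqref{eq:profile} for $v$. If $C_2$ is large, it follows that
\[
|v|\le X^{-2n_2}e^{-\tau'(t_0'-t)}\qquad\text{on }B^t,\quad 0\le t\le t_0'.
\]
This implies the first part of $H(\tau',t_0')$. The second part follows from \eqref{eq:newrange} with $t=t_0$, since $n_2\ge20$.
\end{proof}

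\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau_j=(3/2)^jC_3\log(1/R)$. For $R$ small in terms of $C_3$,
\[
\sum_{j\ge0}C_2\,\tau_j^{-1}\log(\tau_j/R)\le C/C_3 ,
\]
with $C$ independent of $C_3$. Fix $C_3\ge1$ so that this is less than $t_*/2$.

The statement $H(\tau_0,t_*)$ holds for small $R$. Indeed, $R^{-1}\le\tau_0/R\le R^{-2}$, so $\gamma(t)\ge R^{2n_2+C_3}$ for $t\ge0$. The first part thus follows from the infinite order vanishing of $v$ at $0$. Proposition \ref{prop:range}(b), with $R^{1/4}$ in place of $R$, gives range $(R^8,R^{-16M})$ on $B(0,R)\setminus B_*$. This implies the second part.

Fix such an $R$. By Lemma \ref{lem:step}, for every $j$ the statement $H(\tau_j,t^{(j)})$ holds with some $t^{(j)}\ge t_*/2$. Letting $j\to\infty$, we get $v=0$ on $B^{t_*/2}$, which is a neighborhood of $0$. Hence $p\in V$, contrary to the choice of $p$.

So $V=U$, and Lemma \ref{lem:develop} gives the theorem with $\Sigma=\R^3\setminus\Phi(U)$.
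\end{proof}

\subsection{Regular media and the strength of the singularity}

\begin{proof}[Proof of Corollary \ref{cor:regular}]
For a smooth medium in $\R^3$, the equation $Lu=J$ has a unique outgoing solution. For uniqueness see \cite{BCT}; existence follows from the Fredholm alternative. Elliptic regularity and Green's formula show that this defines a solution operator.

Given $u_0$, there is by assumption a solution in $\Omega$ with the same Cauchy data. Extended by $u_0$, it solves $Lu=0$ in $\R^3$, so it equals $Tu_0$ by uniqueness. The medium is therefore invisible, and Theorem \ref{thm:main} applies.

The map $\Phi$ is proper and open, hence onto. On the connected exterior of $\Omega$ it is a local Euclidean isometry, hence the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:singular}]
We have $\det D\Phi=\det\eps$, and $D\Phi^TD\Phi=(\det\eps)\eps^{-1}$ is the cofactor matrix of $\eps$. So $D\Phi$ is bounded, and $\Phi$ has a Lipschitz extension to $\R^3$.

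Mollifying this extension shows that the tangential trace of $\Phi^*E_0$ is the pull-back of $E_0$ by $\Phi|_{\p D}$. This trace vanishes for every plane wave, so the tangential derivative of $\Phi$ is zero almost everywhere. Since $\p D$ is connected, $\Phi$ has a constant value $y_0$ there. The boundary of the compact set $\Sigma$ consists of the limits of $\Phi$ at $\p D$. Hence $\Sigma=\{y_0\}$.

Let $\rho=|\Phi-y_0|$ in $U$, and $\rho=0$ in $D$. Every set $\{\rho<r\}$ is bounded and contains $D$. The coarea formula and the isoperimetric inequality give
\[
\int_{0<\rho<r}|\nabla\rho|\,dx\ge cr .
\]
Since $|\nabla\rho|\le C$ and $|\nabla\rho|^2\le(\det\eps)|\eps^{-1}|$, we have $|\nabla\rho|\le C(\det\eps)^{1/3}|\eps^{-1}|^{1/3}$. Moreover, $\int_{0<\rho<r}\det\eps\,dx=4\pi r^3/3$. H\"older's inequality now yields
\[
\int_{0<\rho<r}|\eps^{-1}|^{1/2}\,dx\ge c\qquad\text{for all }r>0 .
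\]
These sets decrease to the empty set as $r\to0$, so $|\eps^{-1}|^{1/2}$ is not integrable.
\end{proof}

\appendix
\section{Carleman estimates and spherical waves}

The first lemma is the convexified estimate of \cite{KSjU,DKSU}, with the size of the convexification kept as a parameter. We include the proof because the threshold $\tau\ge C/\kappa$ is essential above.

\begin{lemma}\label{lem:carleman}
Let $\phi$ be real, bounded in $C^4$, and satisfy $|\nabla\phi|\ge c$ on an open set in $\R^3$. With $\nu=\nabla\phi/|\nabla\phi|$, suppose that
\begin{equation}\label{eq:pc}
\nabla^2\phi(\nu,\nu)+\nabla^2\phi(e,e)\ge0\qquad\text{for all unit vectors }e\perp\nu .
\end{equation}
Let $\cL$ be a system with bounded lower order coefficients and diagonal principal part $a_l^{jk}\p_j\p_k$, where the matrices $a_l$ are real, symmetric and bounded in $C^3$. There are $\kappa_0$ and $C$, depending only on these bounds, with the following property. If $0<\kappa\le\kappa_0$, $\tau\ge C/\kappa$ and $\psi=\phi+\kappa\phi^2$, then
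\[
\tau\|e^{\tau\psi}z\|_{L^2}+\|e^{\tau\psi}\nabla z\|_{L^2}\le C(\kappa\tau)^{-1/2}\|e^{\tau\psi}\cL z\|_{L^2}
\]
for all test functions $z$ on whose support $|a_l-I|+|\nabla a_l|\le\kappa/C$.
\end{lemma}

\begin{proof}
Lower order terms are absorbed when $\kappa\tau$ is large. So it suffices to treat the Laplacian of the metric $a_l^{-1}$ acting on a real function. All operations below refer to this metric.

Put $f=e^{\tau\psi}z$. Then $-e^{\tau\psi}\Delta z=Af+Bf$, where
\[
A=-\Delta-\tau^2|\nabla\psi|^2,\qquad B=2\tau\nabla\psi\cdot\nabla+\tau\Delta\psi .
\]
Integration by parts gives
\[
2(Af,Bf)=4\tau\int\Big(\nabla^2\psi(\nabla f,\nabla f)+\tau^2\nabla^2\psi(\nabla\psi,\nabla\psi)f^2\Big)-\tau\int(\Delta^2\psi)f^2 .
\]

Now let $\nu=\nabla\psi/|\nabla\psi|$. We have $\nabla^2\psi=(1+2\kappa\phi)\nabla^2\phi+2\kappa\,d\phi\otimes d\phi$. By \eqref{eq:pc} and the smallness of $a_l-I$, there is $c_1>0$ such that
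\[
\nabla^2\psi(\nu,\nu)+\nabla^2\psi(e,e)\ge2c_1\kappa\qquad\text{for unit }e\perp\nu .
\]
With $\theta=\nabla^2\psi(\nu,\nu)-c_1\kappa$, the first integrand is therefore at least
\[
c_1\kappa\big(|\nabla f|^2+\tau^2|\nabla\psi|^2f^2\big)-\theta\big(|\nabla f|^2-\tau^2|\nabla\psi|^2f^2\big)-C|\p_\nu f||\nabla f| .
\]
For the last two terms we use
\[
\int\theta\big(|\nabla f|^2-\tau^2|\nabla\psi|^2f^2\big)=(Af,\theta f)-\int f\,\nabla\theta\cdot\nabla f
\]
and $\tau|\p_\nu f|\le C|Bf|+C\tau|f|$. By Young's inequality,
\[
\|Af+Bf\|^2\ge(c\kappa\tau-C)\big(\|\nabla f\|^2+\tau^2\|f\|^2\big),
\]
which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:three}
Let $\cL$ be the operator \eqref{eq:second}, and let $O$ be sufficiently small. There are $\theta_0>0$ and $C$, with $C\theta_0\le1/2$, such that the following holds. Suppose that $\cL z=0$ in $B(y,4r)\subset O$, that $|z|\le M_1$ on $B(y,r)$, and that $|z|\le M_2$ on $B(y,4r)$, where $0<M_1\le M_2$. Then
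\[
\sup_{B(y,(1+\theta)r)}|z|\le C\theta^{-C}M_1^{1-C\theta}M_2^{C\theta}\qquad\text{for }0<\theta\le\theta_0 .
\]
\end{lemma}

\begin{proof}
Rescale so that the inner ball is the unit ball. Use Lemma \ref{lem:carleman} with $\phi=-\log|y|$ and a fixed small $\kappa$. Take a cutoff that equals $1$ for $1-\theta/2\le|y|\le3$ and is supported in $1-\theta<|y|<7/2$. Together with \eqref{eq:interior}, this bounds the supremum by
\[
C\theta^{-C}\big(e^{C\theta\tau}M_1+e^{-c\tau}M_2\big)
\]
for all $\tau$ above a constant $\tau_*$. Choose $\tau=\tau_*+c^{-1}\log(M_2/M_1)$.
\end{proof}

Next we bound the multipoles. If $\eta\cdot\eta=0$ and $r=|y|$, then $(\eta\cdot\nabla)^k\Gamma=(\eta\cdot y)^k(r^{-1}\p_r)^k\Gamma$. The closed form of the spherical Hankel functions gives
\[
(-r^{-1}\p_r)^k\Gamma=\frac{e^{i\omega r}}{r^{2k+1}}\sum_{j=0}^k\frac{(2k-j)!}{j!\,(k-j)!\,2^{k-j}}(-i\omega r)^j .
\]
The $j$th coefficient is at most $(2k-1)!!/j!$. Hence
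\begin{equation}\label{eq:bessel}
|(\eta\cdot\nabla)^k\Gamma(y)|\le(2k-1)!!\,e^{\omega r}\,|\eta\cdot y|^k\,r^{-2k-1}.
\end{equation}

Finally, separating the even and odd parts in $\zeta_3$, we can write every holomorphic function on $\cQ$ uniquely as $s'(\zeta_1,\zeta_2)+\zeta_3s''(\zeta_1,\zeta_2)$, with $s'$ and $s''$ entire. It therefore has a unique expansion in the monomials $\zeta_1^i\zeta_2^j\zeta_3^l$ with $l\in\{0,1\}$.

\begin{lemma}\label{lem:symbol}
Suppose that $|s(x,\zeta)|\le Pe^{w|\zeta|}$ on $\cQ$, with $w>0$ sufficiently small. Then the coefficients of $s(x,\cdot)$ of total degree $n$ are at most $CP(Cw/(n+1))^n$, and $\cT$ has range $(Cw,CP)$ at $x$.
\end{lemma}

\begin{proof}
Let $\rho=(n+1)/w$. If $\zeta\in\cQ$ has $|\zeta_1|=\rho$ and $|\zeta_2|=2\rho$, then $|\zeta_3|\ge\rho\ge1$ and $|\zeta|\le4\rho$. So $|s'|$ and $|s''|$ are at most $Pe^{4(n+1)}$ on this torus. Cauchy's estimates give the first claim.

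An entire Helmholtz solution has an expansion $f=\sum_{l\ge0}f_l$, convergent in $C^\infty$, with
\[
f_l(x+y)=\int_{S^2}e^{i\omega\theta\cdot y}Y_l(\theta)\,d\theta=4\pi i^lj_l(\omega|y|)\,Y_l(y/|y|).
\]
Here $Y_l$ is a spherical harmonic of degree $l$ and $j_l$ is the spherical Bessel function; see \cite[Chapter 2]{CK}. By the continuity of $\cT$,
\[
\cT f(x)=\sum_{l\ge0}\int_{S^2}s(x,i\omega\theta)\,Y_l(\theta)\,d\theta .
\]
Monomials of degree less than $l$ are orthogonal to $Y_l$. By the first claim, the $l$th term is therefore at most $CP(Cw/(l+1))^l\|Y_l\|_{L^2}$.

For $\omega r\le1$, the power series of $j_l$ gives $j_l(\omega r)\ge(\omega r)^l/(2(2l+1)!!)$. Hence
\[
\|Y_l\|_{L^2}\le C\big(C(l+1)/r\big)^l\sup_{B(x,r)}|f| .
\]
Taking $r$ to be a large constant multiple of $w$ and summing over $l$ proves the second claim.
\end{proof}

\end{document}
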